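# The quartic limit law in the shifted critical window of the Ising model with free boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of the magnetization of the nearest-neighbor Ising model with free boundary conditions in a domain of linear size $L$, in every dimension $d\ge5$. There is an effective critical point $\beta_L$, at distance of order $L^{-2}$ above $\beta_c$, with the following property. Along sequences $\beta_L+tL^{-d/2}$ the rescaled spin field converges to a random multiple of the principal Dirichlet eigenfunction of the domain. The multiple has density proportional to $e^{-W_t}$, where $W_t$ is a quartic Ginzburg–Landau polynomial. This proves, for $d\geq5$, the limit law conjectured by Liu, Panis and Slade. The two-point function has a plateau of the conjectured order, but the plateau is not flat. No small parameter is required.

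## 1. Introduction

Above four dimensions the Ising model on $\mathbb Z^d$ has mean-field critical exponents. Whether a finite system fluctuates like a mean-field model depends on its boundary condition. With free boundary conditions the susceptibility at $\beta_c$ is of order $L^2$ [7, 9], far below the mean-field value $L^{d/2}$. Conjecture 1.6 of Liu, Panis and Slade [12] asserts that the mean-field behavior has only been displaced. It should reappear in a window of width $L^{-d/2}$ around an effective critical point lying in the ordered phase of the infinite system. That window is the subject of this paper.

Our formulation in terms of the speed of approach comes from the work of Ellis, Machta and Otto on the mean-field Blume–Capel model [10]. They let the parameters approach criticality at a speed tied to the number of spins. At a threshold speed the scaled free energy converges to a Ginzburg–Landau polynomial. The polynomial gives the limit law of the spin, and uniform integrability then gives the finite-size magnetization.

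Their argument starts from an interaction that is quadratic in the total spin. We prove that, at the threshold speed, a change in the nearest-neighbor interaction acts as such a quadratic interaction. There is no formula for the free energy, so we identify the polynomial from the Lee–Yang theorem and an estimate of the fourth cumulant.

Let $d\ge5$, and let $\Omega\subset\mathbb R^d$ be a bounded, connected, open set of volume 1 with Lipschitz boundary. Put $\Lambda=L\Omega\cap\mathbb Z^d$ and $V=L^d$. The model gives $\sigma\in\{\pm1\}^\Lambda$ a probability proportional to $\exp(\beta\sum\sigma_x\sigma_y)$, where the sum is over nearest-neighbor pairs in $\Lambda$. Expectation is denoted by $\langle\cdot\rangle$. We define
$$M=V^{-1}\sum_x\sigma_x,\qquad \chi(\beta)=V\langle M^2\rangle,\qquad \Phi(\varphi)=V^{-3/4}\sum_x\varphi(x/L)\sigma_x .$$
Let $\lambda_\Omega$ be the lowest Dirichlet eigenvalue of $-\Delta$ in $\Omega$. Let $\psi>0$ be its eigenfunction, normalized by $\int\psi^2=1$ and extended by 0.

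We construct the effective critical point $\beta_L$ and consider the sequences $\beta_L+tV^{-\alpha}$ with $t\neq0$. The threshold is $\alpha_0=1/2$.

1. ($\alpha=\alpha_0$.) $\Phi(\varphi)$ converges to $X_t\int\varphi\psi$, where $X_t$ has density proportional to $e^{-W_t}$. Distant spins have correlation asymptotic to $V^{-1/2}E[X_t^2]\,\psi(x/L)\psi(y/L)$.
2. ($\alpha>\alpha_0$.) The same holds with $t=0$, for which $W_t$ is a pure quartic.
3. ($0<\alpha<\alpha_0$.) The sequence leaves the window, and $V^{1/4}\langle|M|\rangle$ tends to $0$ or $\infty$.

The conjecture in [12] also covers $d=4$, about which we prove nothing. Our plateau asymptotics are restricted to points at distance of order $L$.

Section 2 collects the known results that we use, and Section 3 states our theorems. Section 4 relates them to finite-size scaling theory and to earlier work. Section 5 develops the estimates on random currents that underlie the proofs in Sections 6–8.

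## 2. Critical structure of the Ising model above four dimensions

On $\mathbb Z^d$ we write $|x|$ for the supremum norm, $B_r(x)=\{y:|y-x|\le r\}$ and $\partial B_r(x)=\{y:|y-x|=r\}$. For $\beta\le\beta_c$ let $\tau_\beta$ be the two-point function on $\mathbb Z^d$, and put $\tau=\tau_{\beta_c}$. The first theorem is due to Duminil-Copin and Panis [9].

**Theorem 2.1.** *For $\beta\le\beta_c$,*
$$\tau_\beta(x)\le C(1+|x|)^{2-d}e^{-c\sqrt{\beta_c-\beta}\,|x|},\qquad \tau(x)\ge c(1+|x|)^{2-d}.$$

It follows that $\tau*\tau(x)\le C(1+|x|)^{4-d}$, $\tau*\tau^2\le C\tau$ and $\tau^2*\tau^2\le C\tau^2$.

We also use three classical facts. The function $\tau$ is nonincreasing in each $|x_i|$ [14]. The Gibbs state at $\beta_c$ is unique [4]. The spontaneous magnetization satisfies $m^*(\beta)\ge c(\beta-\beta_c)^{1/2}$ just above $\beta_c$ [2].

The Griffiths, GHS and Lebowitz inequalities [11] and the Lee–Yang theorem are used freely. By [16] and Griffiths' inequality,
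$$\langle e^{\Phi(\varphi)}\rangle\le\exp\big(\tfrac12\langle\Phi(|\varphi|)^2\rangle\big).\tag{2.1}$$

We next recall the random current representation [1, 4]. Consider a finite graph with couplings $J_e\ge0$ and two-point function $G$. A current $n$ assigns a nonnegative integer to each edge. Its set of sources $\partial n$ consists of the vertices of odd degree. Define
$$\mathbf Z^A(n)=Z^{-1}1\{\partial n=A\}\prod_e J_e^{n_e}/n_e!,$$
where $Z$ makes $\mathbf P=\mathbf Z^\emptyset$ a probability measure. The total mass of $\mathbf Z^A$ is $\langle\sigma_A\rangle$. Juxtaposition in a superscript denotes symmetric difference. Under a product measure, connections and clusters refer to the sum of the currents.

Suppose that $n$ and $n'$ live on two graphs sharing a set of *common* edges with equal couplings. Regard the common part of $n+n'$ as a multigraph, and choose in it, by a fixed rule, a subgraph with sources $A$. Exchanging this subgraph between $n$ and $n'$ preserves weights and changes both source sets by $A$. This is the *switching lemma*.

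A subscript $S$ means that the vertices in $S$ are deleted; thus $G_S(x,y)=0$ if $x$ or $y$ lies in $S$. Given that a cluster equals $S$, the currents outside it are currents on the graph with $S$ deleted. With $U_4$ the fourth Ursell function, the following are standard consequences [1, 11]:
$$\mathbf Z^A[x\leftrightarrow y]\le G(x,y)\langle\sigma_A\sigma_x\sigma_y\rangle,\qquad \langle\sigma_z\sigma_A\rangle\le\sum_{w\in A}G(z,w),\tag{2.2}$$
$$G(x,y)-G_S(x,y)\le \mathbf Z^{xy}[x\leftrightarrow S]\le\sum_{v\in S}G(x,v)G(v,y),\tag{2.3}$$
$$\langle\sigma_x\sigma_y;\sigma_z\sigma_w\rangle=\mathbf Z^{xz}\otimes\mathbf Z^{yw}[x\not\leftrightarrow y]+\mathbf Z^{yz}\otimes\mathbf Z^{xw}[x\not\leftrightarrow y],\tag{2.4}$$
$$-\tfrac12U_4(x,y,z,w)=\mathbf Z^{xy}\otimes\mathbf Z^{zw}[x\leftrightarrow z]\le\sum_vG(x,v)G(y,v)G(z,v)G(w,v).\tag{2.5}$$

The next theorem is due to Panis [18].

**Theorem 2.2.** *As $|y|\to\infty$, the law of the critical current on $\mathbb Z^d$ with sources $x,y$ converges, in total variation on every finite set of edges, to a law $\mathbf P^{x\infty}$. Put $c_b=\mathbf P^{b\infty}\otimes\mathbf P^{0\infty}[b\not\leftrightarrow0]$ and $a=2d\,c_{e_1}$. Then $a>0$ and*
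$$\sum_x\tau_\beta(x)\sim\frac1{a(\beta_c-\beta)}\qquad\text{as }\beta\uparrow\beta_c .$$

The last theorem in this section is Newman's classification [17].

**Theorem 2.3.** *Let $\pi$ be an even probability measure on $\mathbb R$. Suppose that for every $\omega>0$ the Fourier transform of $e^{-\omega x^2}\pi(dx)$ has only real zeros. Then either $\pi=\frac12(\delta_{x_0}+\delta_{-x_0})$, or $\pi$ has a density proportional to*
$$x^{2l}e^{-\gamma_4x^4-\gamma_2x^2}\prod_j(1+x^2/y_j^2)e^{-x^2/y_j^2}.$$
*Here $l\ge0$ is an integer, $\gamma_4\ge0$, $\gamma_2\in\mathbb R$, $y_j>0$ and $\sum_j y_j^{-4}<\infty$. The product may be empty.*

## 3. Main results on the shifted critical window

Given $g>0$, we define the Ginzburg–Landau polynomial
$$W_t(x)=-\frac{at}{2}\,x^2+\frac g{24}\Big(\int\psi^4\Big)x^4 .$$
Let $X_t$ be a random variable with density proportional to $e^{-W_t}$.

**Theorem 3.1.** *Let $d\ge5$. There exist $g>0$, depending only on $d$, and a sequence $\beta_L$ for which the following conclusions hold.*

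*(a) $cL^{-2}\le\beta_L-\beta_c\le CL^{-2}$ for all large $L$.*

*(b) Let $\beta=\beta_L+t_LV^{-1/2}$ with $t_L\to t\in\mathbb R$. For continuous functions $\varphi_1,\dots,\varphi_k$ on $\overline\Omega$,*
$$\big(\Phi(\varphi_i)\big)_{i\le k}\Longrightarrow\Big(X_t\int\varphi_i\psi\Big)_{i\le k},$$
*with convergence of all moments. In particular $V^{1/4}M\Rightarrow X_t\int\psi$.*

For the cube, $\int\psi=(2\sqrt2/\pi)^d$ and $\int\psi^4=(3/2)^d$. Rescaling $x$ and $t$ turns $e^{-W_t}$ into the profile $e^{-x^4/4+sx^2/2}$ of [12]. Thus the theorem gives the conjectured limit law, susceptibility and renormalized coupling constant throughout the window.

The proof shows in turn that only the mode $\psi$ survives, that changing $t$ multiplies its law by a Gaussian factor, and that Theorem 2.3 then leaves only the quartic. The next theorem describes the plateau.

**Theorem 3.2.** *In the setting of Theorem 3.1(b), $\langle\sigma_x\sigma_y\rangle\le C(\tau(x-y)+V^{-1/2})$ for all $x,y\in\Lambda$. If $x/L\to\xi$ and $y/L\to\xi'$ for distinct $\xi,\xi'\in\Omega$, then*
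$$V^{1/2}\langle\sigma_x\sigma_y\rangle\to E[X_t^2]\,\psi(\xi)\psi(\xi').$$

Read literally, Conjecture 1.6 of [12] predicts a constant plateau. By Theorem 3.2 its order is correct, but the factor $\psi(\xi)\psi(\xi')$ must be inserted.

We end this section with the dependence on the speed of approach.

**Corollary 3.3.** *Let $\beta=\beta_L+tV^{-\alpha}$ with $t\ne0$.*

*(a) If $\alpha=1/2$, then $\langle|M|\rangle\sim V^{-1/4}E|X_t|\int\psi$.*

*(b) If $\alpha>1/2$, then $\langle|M|\rangle\sim V^{-1/4}E|X_0|\int\psi$.*

*(c) If $0<\alpha<1/2$, then $V^{1/4}\langle|M|\rangle$ tends to $0$ for $t<0$ and to $\infty$ for $t>0$.*

*(d) If $\alpha\ge1/2$, then $\langle|M|\rangle/m^*(\beta)\to0$.*

*Proof.* Parts (a) and (b) follow from the weak limit, since bounded second moments give uniform integrability.

For (c), the bound $\langle M^4\rangle\le3\langle M^2\rangle^2$ makes $\langle|M|\rangle^2$ comparable to $\langle M^2\rangle$. The latter increases with $\beta$, and $E[X_t^2]$ increases from $0$ to $\infty$ as $t$ runs over $\mathbb R$.

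Part (d) holds because $m^*(\beta)\ge c/L$ and $d>4$. ∎

In [10] the thermodynamic magnetization is much smaller than the finite-size magnetization when the approach is fast. By part (d), a free boundary reverses this comparison.

## 4. The theory of finite-size scaling with a free boundary

This section is heuristic and historical, and the proofs do not depend on it.

Above four dimensions one expects the coarse-grained spin $\phi$ to be governed by a functional
$$\int_{L\Omega}\Big(\frac{aD}2|\nabla\phi|^2-\frac a2(\beta-\beta_c)\phi^2+\frac g{24}\phi^4\Big).$$
Brézin and Zinn-Justin [6] argued that only the lowest mode has non-Gaussian fluctuations. For a free boundary, the case studied by Rudnick, Gaspari and Privman [20], that mode is $\psi$. Substituting $\phi=V^{-1/4}x\,\psi(\cdot/L)$ gives $W_t(x)$ with $t=V^{1/2}(\beta-\beta_c-D\lambda_\Omega L^{-2})$. This agrees with Theorem 3.1.

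The prediction has been disputed. The simulations in [21] support a susceptibility peak of order $L^{d/2}$, while those in [13] were found to fit $L^2$; see Remark 1 in [7]. By Theorem 3.1, $V(\langle M^2\rangle-\langle|M|\rangle^2)$ has order $L^{d/2}$ at $\beta_L$, which excludes the second alternative.

The closest rigorous result is that of Michta, Park and Slade [15]. They obtain the shifted window and its profile for the weakly coupled hierarchical $|\varphi|^4$ model, which has no Euclidean boundary. Park [19] treats the weakly coupled model on the torus. For the Ising model on the torus, [12] proves a plateau up to constants slightly below $\beta_c$. For the Ising model with a free boundary, Camia, Jiang and Newman [7] treat $\beta=\beta_c$, which lies outside the window.

## 5. Currents with a distant source

The goal of this section is Proposition 5.5. It concerns two currents that start at nearby points and end far away. It states that the event that they avoid each other factors into a local part and a distant part.

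Fix $s_0>0$, to be specified in Section 6, and assume throughout that $\beta\le\beta_c+s_0L^{-2}$. We write $\operatorname{avg}=V^{-1}\sum_{x\in\Lambda}$, and $A\approx B$ means that $\operatorname{avg}|A(x)-B(x)|\to0$. Functions on $\Lambda$ are extended by 0. The distance from $x$ to $\mathbb Z^d\setminus\Lambda$ is $\ell(x)$.

We often compare a model with a weaker, primed one. Write $J=J'+J''$, and split each edge into a common edge of coupling $J'$ and an *extra* edge of coupling $J''$. The symbol $\leftrightarrow'$ denotes connection in $n+n'$ through common edges.

The first lemma is the finite-difference inequality of Panis (see [8]), with an avoidance event retained.

**Lemma 5.1.** *Summing over oriented extra edges, we have*
$$\mathbf Z^{xB}\otimes\mathbf P'[x\not\leftrightarrow'B]\le\sum_{(v,w)}J''_{vw}\,\mathbf Z^{wB}\otimes\mathbf Z'^{xv}[v\not\leftrightarrow'w].$$
*For $B=\{z\}$ the left side equals $G(x,z)-G'(x,z)$.*

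*Proof.* On the event on the left, the common cluster of $x$ contains exactly one source. Hence $n$ uses an extra edge $(v,w)$ leaving that cluster. Removing one unit of current from this edge gives the bound $\sum J''_{vw}\mathbf Z^{xBvw}\otimes\mathbf P'[x\leftrightarrow'v\not\leftrightarrow'w]$. Now switch $xv$. The last assertion follows by switching $xz$. ∎

Part (b) of the next lemma is essentially the reflection bound in [7].

**Lemma 5.2.** *(a) $G(x,y)\le C(\tau(x-y)+\chi/V)$ and $\partial_\beta\chi\le C(L^2+\chi)^2$.*

*(b) If $\beta\le\beta_c$, $x\in\Lambda$ and $y\in\mathbb Z^d$, then*
$$0\le\tau_\beta(x-y)-G(x,y)\le C\ell(x)^{2-d}e^{-c\sqrt{\beta_c-\beta}\,\ell(x)}.$$

*Proof.* (a) For the first bound we may assume that $\beta>\beta_c$. Lemma 5.1 with $J'=\beta_c$ gives $G\le\tau+\Pi G$ entrywise, where $\Pi(x,w)=CL^{-2}\tau(x-w)$ on $\Lambda$. We have $\Pi\tau\le C\tau$. The kernel of $\Pi$ has $\ell^{d/(d-1)}$ norm at most $C/L$, so Young's inequality gives $\Pi^d\le C/V$.

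Iterating $d$ times, we obtain
$$G(x,y)\le C\tau(x-y)+CV^{-1}\sum_wG(w,y).$$
Summation over $y$ shows that every row sum of $G$ is at most $C(L^2+\chi)$. This gives the first bound, and Lebowitz's inequality gives the second.

(b) Put $\ell=\ell(x)$. If $|y-x|\geq\ell$, use Theorem 2.1. Otherwise apply the first inequality in (2.3) on $\mathbb Z^d$. The difference is at most the $\mathbf Z^{xy}$-mass of the local event that $y$ is joined, within $B_\ell(x)$, to one of its faces.

Let $\theta$ be the reflection in that face, and approximate $\mathbb Z^d$ by $\theta$-symmetric boxes. Folding turns the two halves of the current into two currents on one half. Switching along a path from $y$ to the face replaces the source $y$ by $\theta y$. The mass is therefore at most $\tau_\beta(x-\theta y)$. Since $|x-\theta y|\ge\ell$, Theorem 2.1 completes the proof. ∎

We now allow a field $h_x\ge0$, represented by edges to a ghost vertex $\mathfrak g$. The symbol $\chi$ always refers to zero field. A sequence of models is *admissible* if
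$$\beta\to\beta_c,\qquad\chi(\beta)=O(V^{1/2}),\qquad\max h_x=O(V^{-3/4}).$$
By Lemma 5.2(a) and the GHS inequality, for $x,y\in\Lambda$,
$$G(x,y)\le C(\tau(x-y)+V^{-1/2}),\qquad G(x,\mathfrak g)\le CV^{-1/4}.\tag{5.1}$$

A *weight* is a function $f\ge0$ on $\Lambda\cup\{\mathfrak g\}$, depending on $L$, with two properties. First, $\max_\Lambda f\to0$. Second, $u=Gf$ is $O(1)$ on $\Lambda$ and $O(V^{1/4})$ at $\mathfrak g$. We put $\sigma(f)=\sum f_z\sigma_z$ and define a measure on pairs $(z,n)$ by
$$\mu_x(z,n)=f_z\mathbf Z^{xz}(n).$$
Its total mass is $u(x)$.

The next two lemmas adapt the mixing argument of Aizenman and Duminil-Copin [3, Section 6]. Their argument uses regularity of the two-point function, which is not available in $\Lambda$ above $\beta_c$. We replace it by an average over $x$.

Let the primed model have coupling $\min(\beta,\beta_c)$ and no field. Fix $m\ge4$ and radii $r_j=m^jr_0$, with $r_0\ge1$ and $r_m\le L$. Let $k^j$ be the uniform distribution on $\{r_j<|p|\le2r_j\}$. Define
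$$k=\frac1m\sum_{j=1}^mk^j,\qquad\tilde k=\frac1{m^2}\sum_{i,j=1}^mk^{\max(i,j)},$$
$$N_x=\sum_p\frac{k(p)}{\tau(p)}1\{x\leftrightarrow'x+p\},\qquad \delta(x)=1-\sum_p\frac{k(p)}{\tau(p)}G'(x,x+p).$$

**Lemma 5.3.** *The quantity $Q(x)=\mu_x\otimes\mathbf P'[(N_x-1)^2]$ satisfies*
$$Q(x)\le u(x)-2k*u(x)+\tilde k*u(x)+C\big(m^{-1}+(r_m/L)^2+\delta(x)\big).\tag{5.2}$$
*The same bound holds after any $S\subset\Lambda$ is deleted from both models, with $u_S=G_Sf$ and $G'_S$ in place of $u$ and $G'$.*

*Proof.* By switching, $\mu_x\otimes\mathbf P'[x\leftrightarrow'p]=G'(x,p)u(p)$. The first moment of $N_x$ is thus at least $k*u(x)-C\delta(x)$.

For the second moment let $S'$ be the common cluster of $p'$. Switch $xp$, condition on $S'$, and apply (2.3):
$$\begin{aligned}\mu_x\otimes\mathbf P'[x\leftrightarrow'p,\ x\leftrightarrow'p']&=\mu_p\otimes\mathbf P'[G'(x,p)-G'_{S'}(x,p)]\\&\le G'(x,p)G'(p,p')u(p')+\sum_yG'(x,y)G'(y,p)\,I(y),\end{aligned}\tag{5.3}$$
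where $I(y)=\mu_p\otimes\mathbf P'[y\leftrightarrow'p'\not\leftrightarrow'p]$.

To bound $I(y)$, switch $yp'$ and condition on the common cluster of $p$. This gives
$$I(y)\le G'(y,p')\sum_zf_z\,\mathbf Z^{pzyp'}\otimes\mathbf P'[p\not\leftrightarrow'\{y,p'\}].$$
Separate the case $p\leftrightarrow'z$, and apply Lemma 5.1 to the remaining case. The sum is at most
$$u(p)G(y,p')+\sum_{(v,w)}J''_{vw}G'(p,v)\big[u(w)G(y,p')+G(w,y)u(p')+G(w,p')u(y)\big],\tag{5.4}$$
where the bracket comes from Lebowitz's inequality. We have $J''\le CL^{-2}$ on lattice edges and $J''\le CV^{-3/4}$ on ghost edges. Hence (5.1) gives
$$I(y)\le C\tau(y-p')\big(\tau(y-p')+L^{-2}\big).$$

Take $x=0$ to simplify the notation. Divide (5.3) by $\tau(p)\tau(p')$, and average $p$ over $k^i$ and $p'$ over $k^j$, where $i\le j$. Since $k^i*\tau(y)\le C(r_i+|y|)^{2-d}$, the sum over $y$ contributes at most $C(r_i/r_j)^{d-2}+C(r_i/L)^2$.

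The first term in (5.3) contributes at most $C$ if $i=j$. If $i<j$, it contributes at most $k^j*u(0)+C/m$, because
$$\sum_{p'}k^j(p')\,\big|\tau(p'-p)/\tau(p')-1\big|\le C|p|/r_j .$$
To verify this bound, move $p$ one unit step at a time. By monotonicity the increments of $\tau$ telescope to $O(r_j^{2-d})$ on each of $O(r_j^{d-1})$ lattice lines.

Averaging over $i$ and $j$ proves (5.2). Deleting vertices only decreases correlations, so the proof applies to the deleted models as well. ∎

Averaging (5.2) over $x$ cancels the terms in $u$, up to $C\operatorname{avg}\delta$. Hence
$$\operatorname{avg}Q\le C\big(m^{-1}+(r_m/L)^2+\operatorname{avg}\delta\big).\tag{5.5}$$
If the radii are fixed, then $\operatorname{avg}\delta\to0$. If $\beta\ge\beta_c$ and $r_m=\eta L$, then Lemma 5.2(b) gives
$$\delta(x)\le\min\{1,C(\eta L/\ell(x))^{d-2}\}.\tag{5.6}$$

Given $x$ and $r<R$, let $n_{\rm in}$ be the current on the edges inside $B_r(x)$. Let $n_{\rm out}$ be the current *off* $B_R(x)$, that is, on all edges not inside $B_R(x)$.

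**Lemma 5.4.** *Fix $r$ and $b\in B_r(0)$. Let $\Delta_R(x)$ be the total variation distance between the following two measures:*

- *the image of $\mu_{x+b}$ under $(n_{\rm in},z,n_{\rm out})$;*
- *the product of the law of $n_{\rm in}$ under $\mathbf P^{x+b,\infty}$ and the image of $\mu_x$ under $(z,n_{\rm out})$.*

*Then $\lim_{R\to\infty}\limsup_{L\to\infty}\operatorname{avg}\Delta_R=0$.*

*Proof.* We use fixed integer radii, and send $L,R,r_0,m$ to infinity in this order. Points with $\ell(x)\le\sqrt L$ may be ignored. Let $y=x+b$, and let $p-y$ lie in the support of $k$.

Let $\mathcal G$ be the event that both of the following hold:

- $n$ uses no extra edge meeting $B_R(x)$;
- $n+n'$ has a subcurrent with sources $yp$ that is supported inside $B_R(x)$ and equals $n+n'$ inside $B_r(x)$.

Switching this subcurrent interchanges $n_{\rm in}$ and $n'_{\rm in}$ and preserves $n_{\rm out}$. For $|\Psi|\le1$ it follows that
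$$\Big|\mu_y\otimes\mathbf P'[\Psi(n_{\rm in},z,n_{\rm out});\,y\leftrightarrow'p]-\mu_p\otimes\mathbf Z'^{yp}[\Psi(n'_{\rm in},z,n_{\rm out})]\Big|\le2\mu_p\otimes\mathbf Z'^{yp}[\mathcal G^c].$$

Under the last measure, take the sum of the clusters of $n$ and the clusters of $n'$ that meet $B_r(x)$. This is a subcurrent of the required kind, except on the following three events.

1. Either $z\in B_R(x)$, or $n$ uses an extra edge meeting $B_R(x)$. This has mass $o(1)$, because $\max_\Lambda f\to0$ and the $\mu_p$-mass of using an extra edge $vw$ is at most $J''_{vw}\langle\sigma_v\sigma_w\sigma_p\sigma(f)\rangle\to0$.
2. $n$ joins $B_r(x)$ to $\partial B_{r_0}(x)$. By (2.2) and Lebowitz's inequality this has mass at most $C\tau(p-y)r^dr_0^{3-d}+o(1)$.
3. $n'$ joins $B_r(x)$ to $\partial B_R(x)$. In the same way this has mass at most $Cr^dR^{3-d}$.

Multiply by $k(p-y)/\tau(p-y)$ and sum over $p$. The first term becomes $\mu_y\otimes\mathbf P'[\Psi N_y]$. This is within $CQ(y)^{1/2}$ of $\mu_y[\Psi]$, an error controlled by (5.5).

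In the second term, $\mathbf Z'^{yp}/\tau(p-y)$ converges locally, as $L\to\infty$, to the critical current with sources $y,p$. By Theorem 2.2 this converges to $\mathbf P^{y\infty}$ as $r_0\to\infty$. Also $k(\cdot-y)$ and $k(\cdot-x)$ differ by $O(r/r_0)$ in $\ell^1$.

We obtain the asserted approximation with $\sum_pk(p-x)\mu_p$ in place of $\mu_x$. The special case $b=0$, with $\Psi$ independent of $n_{\rm in}$, shows that this mixture may be replaced by $\mu_x$. ∎

Now let $f^1,f^2$ be two weights for the same admissible sequence, with distant sources $z_1,z_2$. Let $F_R(x)$ be the event that $z_1$ and $z_2$ are not joined by $n_1+n_2$ off $B_R(x)$.

**Proposition 5.5.** *Every subsequence has a further subsequence, and radii $R_L\to\infty$, with the following property. Put $F(x)=F_{R_L}(x)$ and $q(x)=\mu^1_x\otimes\mu^2_x[F(x)]$. For all $r$ and all $b,b'\in B_r(0)$,*
$$\sup_\Psi\Big|\mu^1_{x+b}\otimes\mu^2_{x+b'}[\Psi;F(x)]-q(x)\,\mathbf P^{x+b,\infty}\otimes\mathbf P^{x+b',\infty}[\Psi]\Big|\approx0 .$$
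*The supremum is over functions $|\Psi|\le1$ of the two currents inside $B_r(x)$ and of the partition of $B_r(x)$ into clusters of the whole of $n_1+n_2$.*

*Proof.* Choose a subsequence along which $\operatorname{avg}\mu^1_x\otimes\mu^2_x[F_R(x)]$ converges for every $R$. By a diagonal argument it suffices to prove the statement with $L\to\infty$ followed by $R\to\infty$.

If the partition is computed inside a fixed box $B_{R'}(x)$, the statement follows from Lemma 5.4. Under the infinite-volume measure this partition equals the true one for large $R'$. It remains to show that, on $F_R(x)$, the two partitions rarely differ under $\mu^1_{x+b}\otimes\mu^2_{x+b'}$.

The events $F_R$ increase with $R$, so their limiting average masses converge. Together with Lemma 5.4, this shows that $F_R\setminus F_{R_0}$ has small limiting average mass, uniformly in $R\ge R_0$, once $R_0$ is large.

Fix such an $R_0\geq r$ and put $B=B_{R_0}(x)$. If the partitions differ, then some $p,p'\in B$ are joined off $B$ but are not joined inside $B_{R'}(x)$. We claim that the intersection of this event with $F_{R_0}(x)$ has mass at most $C(R_0)R'^{\,3-d}+o(1)$. This claim completes the proof.

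Sum out the currents inside $B$, at the cost of a factor $C(R_0)$. What remains is a pair of currents off $B$ with sources $A_1z_1$ and $A_2z_2$, where $A_i\subset B$. The clusters of $z_1$ and $z_2$ are distinct, so by symmetry we may assume that the cluster $S$ of $z_2$ does not contain $p$. Condition on $S$.

Outside $S$, switch so that the second current has sources $pp'$. That current must join $p$ to $\partial B_{R'}(x)\cup\{\mathfrak g\}$. By (2.2), the mass outside $S$ is at most
$$\sum_{w\in B}G(w,z_1)\sum_{v\in\partial B_{R'}(x)\cup\{\mathfrak g\}}G(p,v)G(v,p')\le\big(CR'^{\,3-d}+o(1)\big)\sum_{w\in B}G(w,z_1).$$
For given sets $A_i'=A_i\cap S$, the remaining sum over $S$ is at most
$$\langle\sigma_{A_1'}\rangle\langle\sigma_{A'_2}\sigma_{z_2}\rangle\le\sum_{w\in B}G(w,z_2).$$
Summing against $f^1_{z_1}f^2_{z_2}$ proves the claim. ∎

Define $T(x,y)=\mu^1_x\otimes\mu^2_y[x\not\leftrightarrow y]$.

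**Corollary 5.6.** *Along the subsequence in Proposition 5.5, the following conclusions hold.*

*(a) $T(x+b,x)\approx c_b\,q(x)$. Moreover $c_b\to1$ as $|b|\to\infty$.*

*(b) In zero field, $0\le u^1u^2-q$ and*
$$\operatorname{avg}(u^1u^2-q)\le C\|u^1\|_\infty\|u^2\|_\infty\,\chi^2/V+o(1),$$
*where $C$ depends only on $d$, $\Omega$ and $s_0$.*

*Proof.* The event $\{x+b\not\leftrightarrow x\}$ implies $F(x)$, which gives the first assertion in (a).

In zero field, (2.5) and Lemma 5.2(a) give
$$u^1(x+b)u^2(x)-T(x+b,x)\le C\|u^1\|_\infty\|u^2\|_\infty\big(|b|^{4-d}+\chi^2/V\big)+o(1).$$
By Lemma 5.4, $u^1(x+b)\approx u^1(x)$. Since $c_b\le1$, letting $|b|\to\infty$ proves (b).

Finally take $\beta=\beta_c$ and $f^1=f^2=L^{-2}$ on $\Lambda$. Lemma 5.2(b) gives $\operatorname{avg}u^1u^2\ge c$. As $q\le u^1u^2$, the last display gives $1-c_b\le C|b|^{4-d}$. ∎

A conclusion that does not involve $q$ holds along the full sequence, because it holds along a subsequence of every subsequence.

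## 6. Proof of part (a) of Theorem 3.1

We define a provisional center $\hat\beta_L$ of the window and prove part (a) for it. In Section 7, $\beta_L$ is defined to be $\hat\beta_L$ plus a constant multiple of $V^{-1/2}$. The argument also shows that only the mode $\psi$ survives in the window. There is no field in this section.

For an integer $K\ge1$ put $\beta^K=\beta_c-KL^{-2}$. Normalize $\tau_{\beta^K}$ to be a probability measure and rescale space by $1/L$. By Theorems 2.1 and 2.2 we may pass to a subsequence along which these measures converge, for every $K$, to measures $\rho_K$.

Each $\rho_K$ has the symmetries of the lattice and a density at most $CK|\xi|^{2-d}e^{-c\sqrt K|\xi|}$. Consequently
$$D_K=\frac K2\int\xi_1^2\,d\rho_K\in[c,\bar D],\qquad\int|\xi|^4d\rho_K\le CK^{-2},$$
where $c$ and $\bar D$ depend only on $d$. We now fix $s_0=\bar D\lambda_\Omega+1$.

Let $K\to\infty$ along a sequence for which $D_K\to D$. The Fourier transforms satisfy
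$$0\le K(1-\hat\rho_K(p))\le D_K\|p\|_2^2,\qquad K(1-\hat\rho_K(p))\to D\|p\|_2^2 .\tag{6.1}$$

For continuous $\varphi\ge0$ with $\int_\Omega\varphi^2=1$, put $\Gamma(\beta)=V^{1/2}\langle\Phi(\varphi)^2\rangle$. Take both weights equal to $\varphi(\cdot/L)/(L^2+\chi)$. By (2.4) and Corollary 5.6(a),
$$\partial_\beta\Gamma=(L^2+\chi)^2(a\operatorname{avg}q+o(1)).$$
Corollary 5.6(b) and the Cauchy–Schwarz inequality give
$$\partial_\beta\Gamma\ge a\Gamma^2-\big(C\chi^2/V+o(1)\big)(L^2+\chi)^2 .\tag{6.2}$$
This holds along every admissible sequence. It is therefore uniform over $\beta_c-L^{-1}\le\beta\le\beta_c+s_0L^{-2}$ subject to $\chi\le V^{1/2}$.

For $\varphi=1$ we have $\Gamma=\chi$. Hence we can fix $\varepsilon\in(0,1)$ such that, for large $L$,
$$\partial_\beta\chi\ge a\chi^2/2\qquad\text{if }L^2\le\chi\le\varepsilon V^{1/2}\text{ and }\beta\le\beta_c+s_0L^{-2}.\tag{6.3}$$
Define $\hat\beta_L=\inf\{\beta:\chi(\beta)\ge\varepsilon V^{1/2}\}$. Since $\chi(\beta_c)\le CL^2$, we have $\hat\beta_L>\beta_c$ for large $L$.

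**Lemma 6.1.** *Along the chosen subsequence, $\limsup L^2(\hat\beta_L-\beta_c)\le D\lambda_\Omega$.*

*Proof.* Otherwise there are $s,s'$ with $D\lambda_\Omega<s<s'<s_0$ such that $\hat\beta_L>\beta_c+s'L^{-2}$ infinitely often. Integrating (6.3) between these two levels gives $\chi(\beta_c+sL^{-2})=O(L^2)$ for those $L$.

Choose a nonnegative $\varphi\in C_c^\infty(\Omega)$ with $\|\varphi\|_2=1$ and $D\|\nabla\varphi\|_2^2<s$. By Theorem 2.2, Lemma 5.2(b) and (6.1),
$$\Gamma(\beta^K)\ge\frac{L^2}{aK}\Big(1-\frac{D_K\|\nabla\varphi\|_2^2}K-CKe^{-c\sqrt K}-o(1)\Big).$$

For large fixed $K$, (6.2) gives $\partial_\beta\Gamma\ge(a-o(1))\Gamma^2$ on $[\beta^K,\beta_c+sL^{-2}]$. Hence
$$\Gamma(\beta^K)\le\frac{(1+o(1))L^2}{a(K+s)}.$$
Comparing the two bounds and letting $K\to\infty$ yields $s\le D\|\nabla\varphi\|_2^2$, a contradiction. ∎

We call $\beta=\hat\beta_L+O(V^{-1/2})$ a *window sequence* if $\chi(\beta)=O(V^{1/2})$. By Lemma 6.1 such a sequence is admissible. By the differential inequality in Lemma 5.2(a) it also satisfies $\chi\ge cV^{1/2}$. From now on $X=\Phi(\psi)$.

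**Proposition 6.2.** *Along a window sequence, $\liminf L^2(\beta-\beta_c)>0$. For every continuous $\varphi$, the difference $\Phi(\varphi)-X\int\varphi\psi$ tends to 0 in $L^p$ for every $p<\infty$.*

*Proof.* Let $\varphi\ge0$ and $f=V^{-1/2}\varphi(\cdot/L)$. Along a subsequence, $L^2(\beta-\beta_c)\to s\in[0,D\lambda_\Omega]$ and $u(\lfloor L\cdot\rfloor)$ converges weakly in $L^2(\mathbb R^d)$. The limit $u_\infty\ge0$ vanishes outside $\Omega$.

Apply Lemma 5.1 with $J'=\beta^K$, and let $f'$ be a weight for that model. Then
$$\frac{L^2}V\sum_xf'_x\,(u-G'f)(x)\le(K+s+o(1))\operatorname{avg}_v\sum_{w\sim v}\mu_w\otimes\mu'_v[v\not\leftrightarrow'w].$$
Apart from an event of mass $o(1)$, no extra edge inside $B_r(v)$ is used. The event on the right then implies that $v$ and $w$ are not joined inside $B_r(v)$. Apply Lemma 5.4 to each of the two measures and let $r\to\infty$. We obtain
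$$\frac{L^2}V\sum_xf'_x\,(u-G'f)(x)\le a(K+s)\operatorname{avg}(u\,u')+o(1),\qquad u'=G'f'\le\tau_{\beta^K}*f'.\tag{6.4}$$

Take $f'=L^{-2}\varphi'(\cdot/L)$, with $\varphi'\geq0$ continuous and compactly supported. Since $G'f\le CL^2V^{-1/2}\to0$, it follows that $u_\infty\le(1+s/K)\rho_K*u_\infty$. Multiplying by $u_\infty$ and integrating gives
$$K\int u_\infty(u_\infty-\rho_K*u_\infty)\le s\|u_\infty\|_2^2 .$$
By (6.1) and Fatou's lemma, $u_\infty\in H^1(\mathbb R^d)$ and $D\|\nabla u_\infty\|_2^2\le s\|u_\infty\|_2^2$.

Because $\partial\Omega$ is Lipschitz, $u_\infty\in H_0^1(\Omega)$. Since $s\le D\lambda_\Omega$ and the lowest eigenvalue is simple, $u_\infty$ is a multiple of $\psi$. For $\varphi=1$ we have $\int u_\infty=\lim\chi/V^{1/2}>0$. This forces $s=D\lambda_\Omega\ge c\lambda_\Omega$.

If $\int\varphi_0\psi=0$, we conclude that $\langle\Phi(\varphi_0)\Phi(\varphi)\rangle\to0$ for every $\varphi\ge0$. By linearity $\langle\Phi(\varphi_0)^2\rangle\to0$. The bound (2.1) upgrades this to convergence in every $L^p$. ∎

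Lemma 6.1 and Proposition 6.2 prove part (a) for $\hat\beta_L$. We record one more consequence for later use.

**Lemma 6.3.** *Along a window sequence, suppose that $u(\lfloor L\cdot\rfloor)\to\gamma\psi$ weakly. Then $\liminf u(x)\ge\gamma\psi(\xi)$ whenever $x/L\to\xi\in\Omega$, and the convergence holds in $L^1$.*

*Proof.* Use $Q(x)\ge0$ in (5.2), with $r_m=\eta L$, together with (5.6). Let $L\to\infty$, then $\eta\to0$, and then $m\to\infty$. This gives the lower bound. The lower bound and the convergence of the integrals imply convergence in $L^1$. ∎

## 7. Proof of part (b) of Theorem 3.1

Let $\beta=\hat\beta_L+tV^{-1/2}$. Let $t_*$ be the supremum of those $t$ for which this is a window sequence. By Lemma 5.2(a), $t_*>0$. The proof has three steps.

*Step 1.* Changing $t$ multiplies the limit law of $X$ by a Gaussian factor.

*Step 2.* If $\kappa$ is the variance of the limit law, then its fourth cumulant is $-g\kappa^4\int\psi^4+O(\kappa^6)$.

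*Step 3.* Among the laws in Theorem 2.3, only the quartic is consistent with Step 2.

We begin with Step 1. Write $\langle\cdot\rangle_\theta$ for the measure tilted by $e^{\theta X}$.

**Proposition 7.1.** *For $t<t_*$ and $\theta>0$,*
$$\partial_t\langle X\rangle_\theta=\frac a2\langle X^2;X\rangle_\theta+o(1).$$
*The left side is bounded, uniformly in large $L$, on compact subsets of $\{t<t_*,\ \theta\ge0\}$.*

*Proof.* The tilt is the field $h_x=\theta V^{-3/4}\psi(x/L)$. By (5.1), $f^1=V^{1/4}1_{\mathfrak g}$ and $f^2=V^{-1/2}\psi(\cdot/L)$ are weights. By (2.4),
$$T(x,y)+T(y,x)=V^{1/2}\langle\sigma_x\sigma_y;X\rangle_\theta .\tag{7.1}$$
Since $T$ is bounded, so is the derivative. By Corollary 5.6(a) it equals $a\operatorname{avg}q+o(1)$. We identify $\operatorname{avg}q$ by moving the two arguments of $T$ a distance of order $L$ apart.

Let $\nu_y$ be the image of $\mu^2_y\otimes\mathbf P$ under the cluster $S$ of $y$, restricted to $S\not\ni\mathfrak g$. Conditioning on $S$ gives
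$$T(x,y)=\int u^1_S(x)\,\nu_y(dS).\tag{7.2}$$
Switching gives $\nu_y[v\in S]\le G(y,v)u^2(v)$. Therefore
$$\int\sum_{v\in S}\tau(x-v)\,\nu_y(dS)\le C|x-y|^{4-d}+o(1).\tag{7.3}$$

Use Lemma 5.3 with $r_m=\eta L$; recall that $\beta>\beta_c$. By (2.3), deleting $S$ increases $\delta(x)$ by at most $C\sum_{v\in S}\tau(x-v)$. The left side of (5.2) is nonnegative. Integrating (5.2) for the deleted models against $\nu_y$ thus gives
$$T(x,y)\ge\sum_p(2k-\tilde k)(p)\,T(x+p,y)-C\big(m^{-1}+\eta^2+\delta(x)+|x-y|^{4-d}\big)-o(1).\tag{7.4}$$

For the opposite bound, adjoin an independent current $n'$ with law $\mathbf P'$, and form $N_x$ from $n_1$ and $n'$. Let $N_x^S$ count only connections that avoid $S$. Then
$$1\le N_x^S+|N_x-1|+1\{N_x\ne N_x^S\}.$$
Integrate this over $\{x\not\leftrightarrow y\}$. Given $S$, switching shows that the event that $x\leftrightarrow'v$ avoiding $S$ has mass at most $\tau(x-v)u^1_S(v)$. If $N_x\neq N_x^S$, this event occurs for some neighbor $v$ of $S$. Hence, by (7.3),
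$$T(x,y)\le\sum_pk(p)\,T(x+p,y)+CQ(x)^{1/2}+C|x-y|^{4-d}+o(1).\tag{7.5}$$

Put $x=y+b$ and average over $y$. For fixed $m$ and $\eta$, the rescaled kernel $Vk(\lfloor L\cdot\rfloor-b)$ converges in $L^1$ to a symmetric probability density $k_\infty$ supported in $\{|\xi|\le2\eta\}$.

Approximate $k_\infty(\xi-\xi')$ in $L^1(\Omega^2)$ by finite sums of products of continuous functions. Since $T$ is bounded, (7.1), Proposition 6.2 and (2.1) give
$$\operatorname{avg}_y\sum_pk(p)\,T(y+b+p,y)=\tfrac12\langle X^2;X\rangle_\theta\int\psi\,(k_\infty*\psi)+o(1).$$
The same holds for $\tilde k$. The left sides of (7.4) and (7.5) average to $c_b\operatorname{avg}q+o(1)$.

Now let $L\to\infty$, $\eta\to0$, $m\to\infty$ and $|b|\to\infty$, in this order. By (5.5), (5.6) and Corollary 5.6(a), we obtain $\operatorname{avg}q=\frac12\langle X^2;X\rangle_\theta+o(1)$. ∎

By Proposition 7.1 the Laplace transforms of $X$ are equicontinuous in $t$. By (2.1), every subsequence has a further one along which the law of $X$ converges, for all $t<t_*$, to a law $\pi_t$. Moments and Laplace transforms converge as well. Let $\kappa(t)>0$ be the variance of $\pi_t$.

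Integrate Proposition 7.1 in $\theta$ and $t$, and use uniqueness of the Laplace transform. This gives
$$\pi_t-\pi_0=\frac a2\int_0^t\big(x^2-\kappa(t')\big)\pi_{t'}\,dt'.$$
On each compact set of values of $x$ this is a linear equation with bounded coefficients. Its unique solution is
$$\pi_t(dx)\propto e^{atx^2/2}\,\pi_0(dx).\tag{7.6}$$
This completes Step 1.

For Step 2 we weaken the couplings around a cluster continuously, in the spirit of Aizenman and Graham [5].

**Proposition 7.2.** *We have $\kappa(t)\to0$ as $t\to-\infty$. There is $g=g(d)>0$ such that, in this limit, the fourth cumulant of $\pi_t$ equals*
$$-g\,\kappa(t)^4\int\psi^4+O(\kappa(t)^6).$$

*Proof.* Write $\kappa=\kappa(t)$, with $t\le0$. By Proposition 6.2, $\chi/V^{1/2}\to\kappa(\int\psi)^2$. Hence (6.3) gives $\kappa\le C/|t|$.

All constants below are independent of $t$. Put $H=\tau+\kappa V^{-1/2}$. For large $L$ we have $G\le CH$. With all sums restricted to $\Lambda$,
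$$H*H^2\le CH,\qquad\sum_{w:|w-v|>r}H(v-w)^2\le C(r^{4-d}+\kappa^2).$$

Take both weights equal to $f=\kappa^{-1}V^{-1/2}\psi(\cdot/L)$. Then $u\le C$, and $u\to\psi$ in $L^1$ by Proposition 6.2 and Lemma 6.3. Corollary 5.6(b) gives
$$\operatorname{avg}(u^2-q)\le C\kappa^2+o(1),\qquad\operatorname{avg}q^2=\int\psi^4+O(\kappa^2)+o(1).\tag{7.7}$$
The fourth cumulant of $X$ is $-\kappa^4\mathcal U$, where
$$\mathcal U=-V^{-1}\sum f_xf_yf_zf_w\,U_4(x,y,z,w).$$

*A formula for $\mathcal U$.* Let $\Theta_e(S,\lambda)=\langle\sigma_e;\sigma(f)^2\rangle$, computed after multiplying by $\lambda\in[0,1]$ the couplings of all edges meeting $S$. By (2.4), $0\le\Theta_e\le C$. For $v\in S$ put
$$Y_v(S)=\sum_{e\ni v}\frac1{|e\cap S|}\int_0^1\Theta_e(S,\lambda)\,d\lambda .$$
Differentiating in $\lambda$ shows that
$$\sum_{z,w}f_zf_w(G-G_S)(z,w)=\sum_{v\in S}\big(f_v^2+\beta Y_v(S)\big).$$
In (2.5), condition on the cluster $S$ of $x$, insert this identity, and switch $xv$. With $S_v$ the cluster of $v$, we obtain
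$$\mathcal U=2\beta\operatorname{avg}_v\,\mu_v\otimes\mu_v[Y_v(S_v)]+o(1).\tag{7.8}$$

*Localization.* We claim that for arbitrary couplings $0\le J\le\beta$, and for edges $e=xy$ and $e'=ww'$,
$$|\partial\Theta_e/\partial J_{e'}|\le CH(x-w).\tag{7.9}$$
As in (7.2), $\Theta_e=2\sum_S\nu_y(S)u_S(x)$. Here $\nu_y(S)=\omega(S)(Z_S/Z)^2$, where $\omega(S)$ is the total weight of the currents inside $S$. We differentiate the three factors.

1. Lebowitz's inequality bounds the derivative of $u_S(x)$ by $CH(x-w)$.
2. The logarithmic derivative of $Z_S/Z$ is $(G_S-G)(w,w')$. By (2.3) it contributes at most $C\sum_pG(y,p)G(w,p)G(p,w')\le CH(x-w)$.
3. Differentiating $\omega(S)$ removes one unit of current from $e'$ in one of the two currents. Afterwards $y$ is still joined to $w$ or $w'$. Switching that connection bounds the contribution by $C\big(G(y,w)+G(y,w')\big)$.

This proves (7.9).

Next, conditioning on the cluster $S_w$ as in [3, Appendix A] gives
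$$\mu_v\otimes\mu_v[w\in S_v]=\mathbf P\otimes\mathbf P[u(v)^2-u_{S_w}(v)^2]\le2u(v)\,\mu_v\otimes\mathbf P[v\leftrightarrow w]\le CH(v-w).\tag{7.10}$$
By (7.9) and (7.10), replacing $S_v$ by $S_v\cap B_r(v)$ in (7.8) causes an error of at most $C(r^{4-d}+\kappa^2)$.

*The local limit.* Fix a set $E$ with $0\in E\subset B_r(0)$. Let $n(E)$ be the total current on the edges meeting $v+E$. For $e=vy$, (2.4) gives
$$\Theta_e(v+E,\lambda)=\frac{2\,\mu_v\otimes\mu_y[\lambda^{n_1(E)+n_2(E)};\,v\not\leftrightarrow y]}{\mathbf P[\lambda^{n(E)}]^2}.$$
The quantity $\mathbf P[\lambda^{n(E)}]$ is the expectation of a positive local function of the spins. By uniqueness of the critical Gibbs state, it converges uniformly over $\lambda$ and over $v$ with $\ell(v)\ge\sqrt L$. Proposition 5.5 applies to the numerator. Thus $Y_v(v+E)\approx Y(E)q(v)$, for a constant $Y(E)$ depending only on $E$ and $d$.

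Proposition 5.5 also gives
$$\mu_v\otimes\mu_v[S_v\cap B_r(v)=v+E;\,F(v)]\approx p_r(E)\,q(v),$$
where $p_r(E)$ is the corresponding probability under $\mathbf P^{0\infty}\otimes\mathbf P^{0\infty}$. The complement of $F(v)$ has mass $u^2-q$. Putting $g_r=2\beta_c\sum_Ep_r(E)Y(E)$, we conclude that
$$\mathcal U=g_r\operatorname{avg}q^2+O(r^{4-d}+\kappa^2)+o(1).$$

By (7.8), $\mathcal U\le C$. Taking $\kappa$ small in (7.7) therefore shows that the sequence $g_r$ is bounded. Define $g=\limsup_r g_r$, which depends only on $d$. Then
$$\lim_L\mathcal U=g\int\psi^4+O(\kappa^2).$$

*Positivity of $g$.* In $Y_v$ keep a single edge $e$ and restrict the integral to $\lambda\ge1-\lambda_0$. By (7.9),
$$Y_v(S)\ge\frac{\lambda_0}2\Big(\Theta_e(\emptyset,1)-C\lambda_0\sum_{w\in S}H(v-w)\Big).$$
We have $\Theta_e(\emptyset,1)\approx2c_{e_1}q(v)$. By (7.10) the sum over $w$ has bounded integral. For small $\lambda_0$, (7.7) and (7.8) give $\lim_L\mathcal U\ge c>0$ uniformly in small $\kappa$. Hence $g>0$. ∎

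We now carry out Step 3. Since $\psi\ge0$, the Lee–Yang theorem and Hurwitz's theorem show that the Fourier transform of every $\pi_t$ has only real zeros. By (7.6), Theorem 2.3 applies to $\pi_0$.

The two-point case is excluded, because in that case $\kappa(t)$ would be constant. Thus $\pi_t$ has a density proportional to $x^{2l}\exp(-\omega x^2/2+w(x))$, where $\omega=2\gamma_2-at$ and
$$w\le0,\qquad w(x)=-w_4x^4+w_6x^6+O(x^8),\qquad w_6=\frac13\sum_jy_j^{-6}.$$

Let $t\to-\infty$. The ratio of the fourth moment to $\kappa^2$ tends to $(2l+3)/(2l+1)$. By Proposition 7.2 it tends to 3, so $l=0$.

Expanding around the Gaussian gives $\kappa=\omega^{-1}+O(\omega^{-3})$ and the fourth cumulant
$$-24w_4\kappa^4+360w_6\kappa^5+O(\kappa^6).$$
The expansion in Proposition 7.2 has no term of order $\kappa^5$. Hence $w_6=0$, so the product in Theorem 2.3 is empty, and $24w_4=g\int\psi^4$.

It follows that $\pi_t$ is the law of $X_{t-t_0}$ for some $t_0\in\mathbb R$. The condition $\kappa(0)(\int\psi)^2=\varepsilon$ determines $t_0$ uniquely, so the full sequence converges.

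If $t_*$ were finite, $\kappa(t)$ would stay bounded as $t\uparrow t_*$. The inequality $\partial_\beta\chi\le C(L^2+\chi)^2$ would then keep $\chi/V^{1/2}$ bounded beyond $t_*$. Hence $t_*=\infty$.

We set $\beta_L=\hat\beta_L+t_0V^{-1/2}$. Equicontinuity allows $t$ to be replaced by $t_L\to t$. Proposition 6.2 gives the joint limit, and (2.1) gives convergence of moments. The proof of Theorem 3.1 is complete. ∎

## 8. Proof of Theorem 3.2

The uniform upper bound is Lemma 5.2(a). For the limit we need sources concentrated at one point. In zero field, call $f$ *singular at $z$* if it is a multiple of $1_z$ and $u(y)\le CL^{d-2}\tau(y-z)$.

**Lemma 8.1.** *Fix $\zeta>0$, and let $f$ be singular at $z$. Then (5.2) holds for $|x-z|\ge\zeta L$ and $r_m\le\zeta L/8$, with $C$ depending on $\zeta$. Lemma 5.4 holds with the average restricted to these $x$.*

*Proof.* The function $u$ is bounded outside $B_{\zeta L/2}(z)$. Its values inside that box enter the proof of Lemma 5.3 only through $u(w)$ and $u(y)$ in (5.4).

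For the first, $L^{-2}\sum_w\tau(p-w)u(w)$ is still bounded. For the second, the points $y\in B_{\zeta L/2}(z)$ are at distance at least $\zeta L/4$ from $x$, $p$ and $p'$. They add at most
$$CL^{3(2-d)}L^{-2}\sum_yu(y)\le CL^{4-2d}$$
to (5.3). This adds at most $C(r_m/L)^{2d-4}$ to (5.2), which is absorbed.

Restricting the average adds a boundary term $Cr_m/L$ to (5.5). The rest of the proof of Lemma 5.4 uses $u$ only near $x$. It uses the smallness of $f$ only to exclude $z\in B_R(x)$, which now holds automatically. ∎

Work along the sequence in Theorem 3.1(b). Let $f$ be either $V^{-1/2}\varphi(\cdot/L)$, with $\varphi\ge0$ continuous, or $V^{1/2}1_y$, with $y/L\to\xi'\in\Omega$. The latter is singular at $y$.

Suppose that $u(\lfloor L\cdot\rfloor)\to\gamma\psi$ weakly. We claim that
$$u(x)\to\gamma\psi(\xi)\qquad\text{whenever }x/L\to\xi\in\Omega,\tag{8.1}$$
provided that $\xi\ne\xi'$ in the singular case.

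The rescaled functions $u$ are uniformly integrable. By Lemma 8.1, the proof of Lemma 6.3 applies in both cases. It gives the lower bound in (8.1) and convergence in $L^1$.

For the upper bound we use (6.4) with $f'=L^{d-2}1_x$, which is singular at $x$. In the derivation of (6.4), the points $v$ within $\zeta L$ of $x$ or $y$ contribute $O(\zeta^2)$, and Lemma 8.1 applies to the others. Letting $\zeta\to0$ shows that (6.4) remains valid.

Its left side is $u(x)-G'f(x)$, and $G'f(x)=O(L^{2-d/2})\to0$. Passing to a subsequence as in Section 6, we obtain
$$\limsup u(x)\le(1+s/K)\,\gamma\,(\rho_K*\psi)(\xi).$$
Letting $K\to\infty$ proves (8.1).

Apply (8.1) first to $f=V^{-1/2}\varphi(\cdot/L)$, at the point $y$. By Theorem 3.1, $\gamma=E[X_t^2]\int\varphi\psi$. Since $\varphi$ is arbitrary, $V^{1/2}G(\lfloor L\cdot\rfloor,y)$ converges weakly to $E[X_t^2]\psi(\xi')\psi$. A second application of (8.1), to $f=V^{1/2}1_y$, completes the proof of Theorem 3.2. ∎

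## References

[1] Aizenman, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models. *Comm. Math. Phys.* **86** 1–48.

[2] Aizenman, M., Barsky, D. J. and Fernández, R. (1987). The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.* **47** 343–374.

[3] Aizenman, M. and Duminil-Copin, H. (2021). Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. *Ann. of Math.* **194** 163–235.

[4] Aizenman, M., Duminil-Copin, H. and Sidoravicius, V. (2015). Random currents and continuity of Ising model's spontaneous magnetization. *Comm. Math. Phys.* **334** 719–742.

[5] Aizenman, M. and Graham, R. (1983). On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions. *Nuclear Phys. B* **225** 261–288.

[6] Brézin, E. and Zinn-Justin, J. (1985). Finite size effects in phase transitions. *Nuclear Phys. B* **257** 867–893.

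[7] Camia, F., Jiang, J. and Newman, C. M. (2021). The effect of free boundary conditions on the Ising model in high dimensions. *Probab. Theory Related Fields* **181** 311–328.

[8] Duminil-Copin, H., Markar, A., Panis, R. and Slade, G. (2026). A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

[9] Duminil-Copin, H. and Panis, R. (2025). New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. *Comm. Math. Phys.* **406**.

[10] Ellis, R. S., Machta, J. and Otto, P. T.-H. (2010). Asymptotic behavior of the finite-size magnetization as a function of the speed of approach to criticality. *Ann. Appl. Probab.* **20** 2118–2161.

[11] Fernández, R., Fröhlich, J. and Sokal, A. D. (1992). *Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory.* Springer, Berlin.

[12] Liu, Y., Panis, R. and Slade, G. (2024). The torus plateau for the high-dimensional Ising model. arXiv:2405.17353.

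[13] Lundow, P. H. and Markström, K. (2016). The scaling window of the 5D Ising model with free boundary conditions. arXiv:1601.04053.

[14] Messager, A. and Miracle-Solé, S. (1977). Correlation functions and boundary conditions in the Ising ferromagnet. *J. Stat. Phys.* **17** 245–262.

[15] Michta, E., Park, J. and Slade, G. (2023). Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2306.00896.

[16] Newman, C. M. (1975). Inequalities for Ising models and field theories which obey the Lee–Yang theorem. *Comm. Math. Phys.* **41** 1–9.

[17] Newman, C. M. (1976). Fourier transforms with only real zeros. *Proc. Amer. Math. Soc.* **61** 245–251.

[18] Panis, R. (2024). The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model. arXiv:2406.15243.

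[19] Park, J. (2025). Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$. arXiv:2511.06321.

[20] Rudnick, J., Gaspari, G. and Privman, V. (1985). Effect of boundary conditions on the critical behavior of a finite high-dimensional Ising model. *Phys. Rev. B* **32** 7594–7596.

[21] Wittmann, M. and Young, A. P. (2014). Finite-size scaling above the upper critical dimension. *Phys. Rev. E* **90** 062137.
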